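\documentclass[11pt,a4paper,oneside]{amsart}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\spec}{\mathop{\mathrm{spec}}}
\newcommand{\dist}{\mathop{\mathrm{dist}}}
\newcommand{\tr}{\mathop{\mathrm{tr}}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{\bf Remark}

\begin{document}

\title[Localization for Poisson point interactions]{Localization for Poisson
point interactions up to the effective band edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Schr\"odinger operator in $\RR^3$ with identical point
scatterers of scattering length $a$ at the points of a Poisson process of
density $\rho$. For small $\rho|a|^3$ we prove Anderson localization at all
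energies $E$ with $aE\ge0$ and
$E\le 4\pi\rho a-\rho^2a^4|\log(\rho|a|^3)|^{40}$. Up to the logarithm, this
reaches the window in which the mobility edge is expected. For $a>0$ the
localized states have positive energies. The proof is based on a finite volume
analysis of the Weyl matrix of the scatterers.
\end{abstract}

\maketitle

\section*{Introduction}

This paper deals with the quantum Lorentz gas with zero-range scatterers: a
particle in $\RR^3$ interacts with identical point impurities of scattering
length $a$, placed at the points of a Poisson process of density $\rho$. Only
the positions are random. We show that this model exhibits Anderson
localization, and that at low density localization persists almost up to the
predicted mobility edge.

The physical theory goes back to Foldy~\cite{Fo} and Lifshitz~\cite{Li}. To
leading order the scatterers act as the constant potential $4\pi\rho a$, and the
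states below this \emph{effective band edge} should be localized. The heuristic
Ioffe--Regel rule compares the wave number $(E-4\pi\rho a)^{1/2}$ with the
inverse mean free path $4\pi\rho a^2$. It thus puts the mobility edge in a window
of width about $\rho^2a^4$ around $4\pi\rho a$; see~\cite{SS} for numerical work
on point scatterers. The effective potential was derived in a homogenization
limit in~\cite{FHT}, see also~\cite{CCF}, but such limits do not determine the
spectral type. Kaminaga, Mine and Nakano proved that the operator is
self-adjoint with spectrum $\RR$~\cite{KMN1}, and that its integrated density of
states decays only as a power at $-\infty$~\cite{KMN2}. Localization is known, at
negative energies, for point interactions on a lattice with absolutely
continuous random couplings~\cite{BMG,HKK1,HKK2}. For Poisson models with bounded
single site potentials it is known near the bottom of the spectrum~\cite{GHK}.
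The present model has neither random couplings nor a spectral bottom, and to our
knowledge localization had not been proved for it at any energy. In precision,
the closest result is that of Elgart~\cite{El} for the Anderson model on $\ZZ^3$
with small coupling $g$. It reaches the distance $g^{4-\epsilon}$ from the
renormalized band edge; here $g^2$ corresponds to $\rho a^2$.

We follow the strategy of Klopp and Pankrashkin~\cite{KP} for quantum graphs: the
Weyl function of a self-adjoint extension turns the problem into an energy
dependent discrete one, on which a finite volume criterion is checked. Two new
difficulties arise. First, at positive energies the Weyl matrix has long range
entries, and decay comes only from cancellations between many scatterers. We
capture them by inserting the scatterers one at a time while removing an
effective medium, so that Krein's formula produces an approximate martingale.
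This is a Poisson version of the characteristic flows used for random
matrices~\cite{SW}, with a correction term which is needed to reach the scale
$\rho^2a^4$. Second, two scatterers at a distance close to $|a|$ are resonant, and
a box of the relevant size may contain many such pairs. These get a Weyl matrix
of their own, relative to the medium formed by all the other points.

The main result is theorem~\ref{th-main}. With
\begin{equation}\label{eq-star}
E_*:=4\pi\rho a-\rho^2a^4\,\big|\log(\rho|a|^3)\big|^{40}
\end{equation}
and $\rho|a|^3$ small, it gives dense pure point spectrum with exponentially
decaying eigenfunctions in $[0,E_*]$ if $a>0$, and in $(-\infty,E_*]$ if $a<0$.
The operator is constructed in section~\ref{s1}. Section~\ref{s2} contains a
Wegner estimate, obtained by dilating the configuration, and section~\ref{s3} the
finite volume criterion. We apply it at large negative energies and arbitrary
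density in section~\ref{s4}, and near the effective band edge in
section~\ref{s5}. The letters $C,c$ denote positive absolute constants.

\section{Schr\"odinger operator with point interactions}\label{s1}

\subsection{Construction of Hamiltonians}

The general theory can be found in~\cite{AGHH}. Let $Y\subset\RR^3$ be locally
finite and $\alpha\in\RR$. For $\alpha\ne0$ the scattering length is
$a:=-1/(4\pi\alpha)$. For an open set $U$, let $\cD(U)$ consist of those
$u\in L^2(U)$ for which there are $f\in L^2(U)$ and numbers $q_y$, the
\emph{charges} of $u$, such that
\begin{equation}\label{eq-bc}
-\Delta u=f+\sum_{y\in Y\cap U}q_y\delta_y,\qquad
u(x)=\frac{q_y}{4\pi|x-y|}+\alpha q_y+o(1)\quad\text{as }x\to y\in Y\cap U.
\end{equation}
We write $Hu:=f$, and call $u$ a \emph{solution at energy $E$} if $f=Eu$. The
Hamiltonian $H$ has the domain $\cD(\RR^3)$.

By interior regularity, both coefficients in the expansion at $y$ are bounded
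functionals of the restriction of $(u,f)$ to a small ball. Hence \eqref{eq-bc} is
preserved under weak $L^2_{\rm loc}$ limits of $(u,f)$. Let
$d_y:=\min(1,\dist(y,Y\setminus\{y\}))$. Testing \eqref{eq-bc} with a bump
function of width $d_y/2$ gives
\begin{equation}\label{eq-charge}
|q_y|\le Cd_y^{-1/2}\big(\|u\|+\|Hu\|\big),\qquad u\in\cD(\RR^3).
\end{equation}

Put $G_\kappa(x):=e^{-\kappa|x|}/(4\pi|x|)$, $\kappa>0$. Assume that $1/d_y$ grows
at most polynomially in $y$. For $u\in\cD(\RR^3)$ one then has
\begin{equation}\label{eq-w}
w:=u-\sum_yq_yG_\kappa(\cdot-y)=G_\kappa*(H+\kappa^2)u,
\end{equation}
and the boundary conditions read
\begin{equation}\label{eq-weyl}
\Big(\alpha+\frac{\kappa}{4\pi}\Big)q_x-\sum_{y\ne x}G_\kappa(x-y)q_y=w(x),
\qquad x\in Y.
\end{equation}
The matrix on the left is the \emph{Weyl matrix} at the energy $-\kappa^2$.

For an open cube $\Lambda$, let $H_\Lambda$ be the operator with point
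interactions at $Y\cap\Lambda$ and Dirichlet conditions on $\partial\Lambda$. We
use the following standard facts, see~\cite{BFM,KMN2}. It is self-adjoint and
bounded below, and has compact resolvent. Its form domain is the sum of
$H^1_0(\Lambda)$ and a space of dimension $N:=\#(Y\cap\Lambda)$, and does not
depend on $\alpha$. The form is the Dirichlet form on $H^1_0(\Lambda)$, and it
depends on $\alpha$ only through the term $\alpha\sum|q_y|^2$. In particular, the
$(j+N)$-th eigenvalue of $H_\Lambda$ is at least the $j$-th Dirichlet eigenvalue.

Cutoff functions must be constant near $Y$. The following fact is proved in the
appendix.

\begin{prop}\label{prop-cut}
Let $\Lambda$ have side $L\ge3$ and contain at most $L^4$ points of $Y$, and let
$\Lambda':=\{x\in\Lambda:\dist(x,\partial\Lambda)<1\}$. There is
$\chi\in C_0^\infty(\Lambda;[0,1])$, equal to $1$ on $\Lambda\setminus\Lambda'$,
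with the following property. If $u$ is a solution in $\Lambda$ at an energy
$|E|\le2$, then $\chi u\in\cD(\RR^3)$, the function $(H-E)\chi u$ is supported in
$\Lambda'$, and $\|(H-E)\chi u\|\le CL^8\|u\|_{L^2(\Lambda')}$.
\end{prop}

\subsection{Random Hamiltonians}

From now on $Y$ is the Poisson process of density $\rho$. By \cite[theorem~1,
corollary~4 and theorem~6]{KMN1}, almost surely $H$ is self-adjoint and
$\spec H=\RR$. Pure point spectrum in an interval is therefore automatically
dense there.

We will often use the Mecke formula~\cite{LP}: the expectation of
$\sum F(y_1,\dots,y_n;Y)$ over distinct points of $Y$ equals
$\rho^n\int\EE F(y_1,\dots,y_n;Y\cup\{y_1,\dots,y_n\})\,dy_1\dots dy_n$. It
implies that almost surely, with $\langle y\rangle:=1+|y|$,
\begin{equation}\label{eq-as}
\sum_{y\in Y}\langle y\rangle^{-4}<\infty,\qquad
\inf_{y\in Y}\langle y\rangle^2d_y>0.
\end{equation}
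Changing the unit of length by a factor $t$ replaces $(\rho,\alpha,E)$ by
$(t^3\rho,t\alpha,t^2E)$.

\section{Localization conditions for point interactions}\label{s2}

A \emph{generalized eigenfunction} is a non-zero $u$ which is a solution at the
same energy in every ball and satisfies $\langle x\rangle^{-6}u\in L^2(\RR^3)$.
Although $H$ is not bounded below, the usual criterion holds. The proof is in the
appendix.

\begin{prop}\label{prop-gen}
Let $H$ be self-adjoint and let \eqref{eq-as} hold. If all generalized
eigenfunctions with energies in an interval $I$ are square integrable, then the
spectrum of $H$ in $I$ is pure point.
\end{prop}

The next result replaces averaging over the coupling constants. Averaging along a
radial direction in the space of random parameters was used in~\cite{Kl}, and
along a rescaling of lengths in~\cite{LPPV}. Here the box is dilated together
with its points. We assume
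\begin{equation}\label{eq-sign}
\rho\le1,\quad\text{and either}\quad \alpha\ge0,\ -2\le E\le-L^{-2},
\quad\text{or}\quad \alpha=-\tfrac1{4\pi},\ 0\le E\le1.
\end{equation}

\begin{prop}\label{prop-weg}
Let $L\ge3$ and $\eta>0$, and assume \eqref{eq-sign}. There is a non-random
$t\in[1,1+L^{-3}]$ such that every cube $\Lambda$ of side $tL$ satisfies
\[
\PP\big(\dist(E,\spec H_\Lambda)\le\eta\big)\le CL^{10}\eta.
\]
\end{prop}

\begin{proof}
We may assume $\eta\le L^{-2}$. Consider a cube of side $L$ containing $N$
points, and let $e_j(\beta)$ be the ordered eigenvalues of its operator with the
parameter $\beta$ in place of $\alpha$. Put $F_j(t):=e_j(t\alpha)-t^2E$. The
Poisson law of density $t^3\rho$ in this cube has density at most
$t^{3N}\le e^{3N/L^3}$ with respect to that of density $\rho$. By scaling, the
probability in question is at most
\[
\EE\Big(e^{3N/L^3}\sum_j\mathbf 1\big\{|F_j(t)|\le4\eta\big\}\Big).
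\]
At most $N+CL^3$ indices $j$ can contribute. The functions $F_j$ are locally
Lipschitz. For almost all $t$,
\[
F_j'(t)=\alpha\|q\|^2-2tE,
\]
where $q$ is the vector of charges of a corresponding normalized eigenfunction
$\psi$. By \eqref{eq-sign} the two terms have the same sign. So $F_j$ is
monotone, and $|F_j'|\ge L^{-2}$ if $|E|\ge L^{-2}$.

In the remaining case $\alpha=-1/(4\pi)$ and $0\le E<L^{-2}$. Then
$|F_j|\le4\eta$ implies $|e_j|\le8L^{-2}$, while the Dirichlet Laplacian
$-\Delta_D$ is bounded below by $3\pi^2L^{-2}$. Since
$\psi=(-\Delta_D-e_j)^{-1}\sum q_y\delta_y$ and
$\|\Delta_D^{-1}\delta_y\|\le CL^{1/2}$, we get $1\le C(LN)^{1/2}\|q\|$. Hence
$|F_j'|\ge c/(LN)$ at such $t$.

In all cases $\{t:|F_j(t)|\le4\eta\}$ has length at most $C\eta(L^2+LN)$. The
average of the probability over $t\in[1,1+L^{-3}]$ is thus at most
\[
CL^3\eta\,\EE\big(e^{3N/L^3}(N+L^3)(L^2+LN)\big)\le CL^{10}\eta.\qedhere
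\]
\end{proof}

\section{Finite volume criteria}\label{s3}

An \emph{$L$-cube} is a set $Q=L\big(n+[-\frac12,\frac12)^3\big)$, $n\in\ZZ^3$.
By $Q^j$ we denote $Q$ together with $j$ surrounding layers of $L$-cubes. Solutions
in $Q^j$ are understood as solutions in its interior. Once a scale $L_0$ is fixed,
we put
\[
[u]_U:=\max\big\{\|u\|_{L^2(Q)}:\ Q\subset U\text{ is an $L_0$-cube}\big\}.
\]
The following criterion is a form of the multiscale analysis~\cite{FS,DK}. As
in~\cite{GK}, it starts from a fixed small probability. The passage from a fixed
energy to an interval is in the spirit of~\cite{Ch}.

\begin{theorem}\label{th-crit}
There are absolute constants $p_*>0$ and $L_*$ with the following property. Let
$L_0\ge L_*$ and $\mu L_0\ge300\log L_0$, and let $I$ be a compact interval such
that \eqref{eq-sign} holds with $L=L_0$ for all $E\in I$. Assume that for an
$L_0$-cube $Q$ there is an event, determined by $Y\cap Q^1$ and of probability at
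least $1-p_*$, on which all solutions in $Q^1$ at energies in $I$ satisfy
\begin{equation}\label{eq-init}
[u]_Q\le e^{-\mu L_0}[u]_{Q^1}.
\end{equation}
Then almost surely the spectrum of $H$ in $I$ is pure point, and each
corresponding eigenfunction obeys
$\|u\|_{L^2(|\cdot-x|<1)}\le C_ue^{-\mu|x|/20}$.
\end{theorem}

\begin{proof}
Put $n_k:=21(2k+1)^2$, $L_{k+1}:=n_kL_k$, $\mu_0:=\mu$ and
$\mu_{k+1}:=\mu_k(1-8/n_k)$. The grids are nested, $L_{k+1}\le L_k^2$, and
$\mu_k\ge\mu/2$.

Fix $E\in I$. For each $L_k$-cube $Q$ we construct an event ``$Q$ is good'',
determined by $Y\cap Q^1$, on which
\begin{equation}\label{eq-good}
[u]_Q\le e^{-\mu_kL_k}[u]_{Q^1}
\end{equation}
for all solutions in $Q^1$ at energies $E'\in I$ with $|E'-E|\le L_k^{-40}$. Let
$p_k$ be the probability that $Q$ is bad. For $k=0$ the event is given.

Let $\mathbf Q$ be an $L_{k+1}$-cube, and let $\mathbf Q_j$, $0\le j\le n_k$, be
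$\mathbf Q$ enlarged by $j$ layers of $L_k$-cubes. For an $L_k$-cube $Q$, let
$\Lambda_Q$ be the concentric cube given by proposition~\ref{prop-weg} with
$L=10L_k$ and $\eta=2L_{k+1}^{-40}$. We call $\mathbf Q$ good if
\begin{itemize}
\item $\mathbf Q_{n_k-1}$ contains no two bad $L_k$-cubes $Q,\tilde Q$ with
$Q^1\cap\tilde Q^1=\emptyset$;
\item whenever $Q^6\subset\mathbf Q^1$, one has $\#(Y\cap\Lambda_Q)\le(10L_k)^4$
and $\dist(E,\spec H_{\Lambda_Q})>\eta$.
\end{itemize}
By independence and proposition~\ref{prop-weg},
$p_{k+1}\le(3n_k)^6p_k^2+L_{k+1}^{-29}$. The sequence
$n_k^{34}(L_0/L_k)^{28}$ is bounded by an absolute constant. So, for $p_*$ small
and then $L_*$ large, induction gives
\begin{equation}\label{eq-pk}
p_k\le p_*(L_0/L_k)^{28}.
\end{equation}

Let us check \eqref{eq-good} for a good $\mathbf Q$. All bad cubes of
$\mathbf Q_{n_k-1}$ lie in one set $Q_*^2$. Let $j<n_k$. If $\mathbf Q_j$ does not
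meet $Q_*^2$, then
\begin{equation}\label{eq-layer}
[u]_{\mathbf Q_j}\le e^{-\mu_kL_k}[u]_{\mathbf Q_{j+1}}.
\end{equation}
Suppose instead that $\mathbf Q_j\supset Q_*^6$. The boundary layer of
$\Lambda_{Q_*}$ lies in $Q_*^5\setminus Q_*^4$, which consists of good cubes.
Proposition~\ref{prop-cut} and the bound on the resolvent of $H_{\Lambda_{Q_*}}$
give
\[
[u]_{Q_*^2}\le L_{k+1}^{60}[u]_{Q_*^5\setminus Q_*^4}
\le L_k^{120}e^{-\mu L_k/2}[u]_{Q_*^6}\le\tfrac12[u]_{\mathbf Q_j}.
\]
Thus the maximum defining $[u]_{\mathbf Q_j}$ is attained in a good cube, and
\eqref{eq-layer} holds again. At most eight values of $j$ fall under neither case,
and for them $[u]_{\mathbf Q_j}\le[u]_{\mathbf Q_{j+1}}$. This proves
\eqref{eq-good} at the scale $L_{k+1}$.

Now take an $L_k^{-40}$-net in $I$ with at most $CL_k^{40}$ points. Let $Q_{(k)}$
be the $L_k$-cube centered at $0$. Consider the event that, at some energy of the
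net, $Q_{(k)}$ is bad and so is a cube $Q$ which meets
$\{|x|_\infty\le20L_{k+1}\}$ and has $Q^1\cap Q_{(k)}^1=\emptyset$. By
\eqref{eq-pk} its probability is at most $CL_k^{40}n_k^3(L_0/L_k)^{56}$. Hence
almost surely it occurs for finitely many $k$ only.

Let $u$ be a generalized eigenfunction with energy in $I$, and take for each $k$
the nearest point of the net. As $u\ne0$ grows at most polynomially,
\eqref{eq-good} shows that $Q_{(k)}$ is bad for all large $k$. So the cubes $Q$
above are good. For $10L_k\le|x|_\infty\le10L_{k+1}$ we can therefore iterate
\eqref{eq-good} $\lfloor|x|_\infty/(2L_k)\rfloor$ times, starting from the cube
containing $x$. This gives the stated decay, and proposition~\ref{prop-gen}
concludes the proof.
\end{proof}

\section{Localization at large negative energies}\label{s4}

The first application requires no smallness of the density. It includes the case
$\alpha=0$ of infinite scattering length.

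\begin{theorem}\label{th-neg}
There is an absolute constant $C_0$ such that, for all $\alpha\ge0$ and $\rho>0$,
the spectrum of $H$ in $(-\infty,-C_0\rho^{2/3}]$ is almost surely pure point. An
eigenfunction with eigenvalue $E$ in this set satisfies
$\|u\|_{L^2(|\cdot-x|<1)}\le C_ue^{-c\sqrt{|E|}\,|x|}$.
\end{theorem}

\begin{proof}
Cover the half-line by the intervals $[2E_0,E_0]$, $E_0=-2^jC_0\rho^{2/3}$,
$j\ge0$. After scaling, such an interval becomes $I=[-2,-1]$ and the density is at
most $C_0^{-3/2}$. Suppose that $Q^1$ contains no point of $Y$. A solution at
energy $-\kappa^2\in I$ then satisfies $\chi u=G_\kappa*(H+\kappa^2)\chi u$, with
$\chi$ from proposition~\ref{prop-cut}. Hence
$[u]_Q\le CL_0^Ce^{-L_0}[u]_{Q^1}$, which gives \eqref{eq-init} with $\mu=1/2$ for
a large absolute $L_0$. The cube $Q^1$ is empty with probability at least
$1-27L_0^3C_0^{-3/2}$, so theorem~\ref{th-crit} applies for large $C_0$.
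\end{proof}

\section{Localization up to the effective band edge}\label{s5}

\begin{theorem}\label{th-main}
There is an absolute constant $c_0>0$ with the following property. Let
$0<\rho|a|^3\le c_0$, and let $E_*$ be given by \eqref{eq-star}. Then almost surely
the spectrum of $H$ is dense pure point in $[0,E_*]$ if $a>0$, and in
$(-\infty,E_*]$ if $a<0$. An eigenfunction with eigenvalue $E$ in this set
satisfies
\[
\|u\|_{L^2(|\cdot-x|<1)}\le C_u\exp\big(-c\sqrt{4\pi\rho a-E}\,|x|\big).
\]
\end{theorem}

\begin{rem}
We do not prove delocalization above the window, so the optimality of $E_*$ up to
the logarithm remains a physical prediction. The exponent $40$ has not been
optimized. Negative energies for $a>0$ are not covered, because the two terms of
$F_j'$ in the proof of proposition~\ref{prop-weg} then have opposite signs.
\end{rem}

By scaling we take $|a|=1$, so that $\rho$ is small. By theorem~\ref{th-neg} it is
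enough to treat energies $E\le E_*$ with $aE\ge0$ and $|E|\le\rho^{1/2}$. Fix such
an $E$ and put
\begin{gather*}
v:=4\pi\rho a,\qquad\lambda:=\log(1/\rho),\qquad K:=\lambda^4,\qquad M:=1/K,\\
\ell:=\lambda^2(v-E)^{-1/2},\qquad L_0:=\ell/3.
\end{gather*}
Then
\begin{equation}\label{eq-small}
\rho^{-1/4}\le\ell,\qquad\rho\ell\le\lambda^{-18}.
\end{equation}
Let $Q$ be an $L_0$-cube, let $B$ be the closure of $Q^1$, and let $X:=Y\cap B$.
Below, $o(1)$ refers to $\rho\to0$ and is uniform in $E$.

\subsection{Reduction to a bounded kernel}

Let $\Theta:=M^2+E$, and let $\xi=v+O(\rho^2K^2)$ be the small root of
$\xi^2-\Theta\xi+v\Theta=0$. Then
\[
(p^2-E)(p^2+M^2)+v\Theta=(p^2+m^2)(p^2+M_1^2),\qquad
m^2:=\xi-E,\quad M_1^2:=M^2-\xi.
\]
Note that $m^2=(v-E)(1+o(1))$. Thus $m\ell=\lambda^2(1+o(1))$ and
$\rho K\le m\le C\rho^{1/4}$. Let $k_0$ be the convolution kernel with the symbol
$\Theta/\big((p^2+m^2)(p^2+M_1^2)\big)$, that is,
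\[
k_0(x)=\frac{Z}{4\pi}\int_m^{M_1}e^{-s|x|}\,ds,\qquad
Z=\frac{\Theta}{\Theta-2\xi}=1+O(\rho K^2).
\]
With $b(x):=(|x|+K)^{-1}$ one has
\begin{equation}\label{eq-k0}
0<k_0(x)\le Ce^{-m|x|}b(x),\qquad|\nabla k_0|\le Cb^2.
\end{equation}
Define $\gamma$ and $\tau_0$ by
\begin{equation}\label{eq-tau}
\frac1\gamma:=\frac1{4\pi a}-\frac M{4\pi},\qquad
\frac1{\tau_0}:=\frac1\gamma+k_0(0)=\frac1{4\pi a}+O(m).
\end{equation}

\begin{prop}\label{prop-red}
Consider point interactions at $X$ only. Let $\varphi\in\cD(\RR^3)$ have charges
$q$, and put $f:=(H-E)\varphi$ and $w:=\varphi-\sum q_yG_M(\cdot-y)$. Then
\begin{gather}
\gamma^{-1}q_x+\sum_{y\ne x}G_M(x-y)q_y=-w(x),\qquad x\in X,\label{eq-r1}\\
w=g*f+k_0*\Big(\sum_yq_y\delta_y+vw\Big),\label{eq-r2}
\end{gather}
where the kernel $g$ satisfies $|g|\le CG_m$.
\end{prop}

\begin{proof}
The first equation is \eqref{eq-weyl} with $\kappa=M$. Next,
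$(-\Delta-E)w=f+\Theta\,G_M*\sum q_y\delta_y$. Add $v\Theta\,G_M*w$ to both sides.
The operator on the left then has an inverse with the symbol
$(p^2+M^2)/\big((p^2+m^2)(p^2+M_1^2)\big)$. Its kernel $g$ is a combination of
$G_m$ and $G_{M_1}$ with bounded coefficients, and $\Theta\,g*G_M=k_0$.
\end{proof}

If the sum in \eqref{eq-r1} is dropped, the equations involve only the bounded
kernel $k_0$ and the measure $\gamma\sum\delta_y-v\,dx$. We study this problem
first and restore the sum afterwards.

For continuous kernels $F,F'$ on $B\times B$ and a finite real measure $\nu$ on
$B$, write $F\nu F'$ for the kernel $\int F(x,z)F'(z,y)\nu(dz)$. Put
$e(x,y):=e^{-m|x-y|}$ and
\[
\|F\|_*:=\sup_{x,y\in B}\frac{|F(x,y)|}{e(x,y)b(x-y)},\qquad
\|\nu\|_\sharp:=\sup_{x\in B}\int b(x-z)|\nu|(dz).
\]
Since $b(x-z)b(z-y)\le b(x-y)\big(b(x-z)+b(z-y)\big)$, one has
\begin{equation}\label{eq-3g}
\|F\nu F'\|_*\le2\|F\|_*\|\nu\|_\sharp\|F'\|_*.
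\end{equation}
Call $\nu$ \emph{admissible} if $1+k_0\nu$ is invertible on $C(B)$. In this case
$k^\nu:=(1+k_0\nu)^{-1}k_0$ is a symmetric kernel, and
$(1+k_0\nu)^{-1}=1-k^\nu\nu$. If moreover
$\|k^\nu\|_*\|\nu'\|_\sharp\le1/4$, then by a Neumann series $\nu+\nu'$ is
admissible and
\begin{equation}\label{eq-pert}
k^{\nu+\nu'}=k^\nu-k^\nu\nu'k^{\nu+\nu'},\qquad
\|k^{\nu+\nu'}-k^\nu\|_*\le4\|k^\nu\|_*^2\|\nu'\|_\sharp.
\end{equation}
Differentiating $k^\nu=k_0-k_0\nu k^\nu$ and using \eqref{eq-k0}, we see that
\begin{equation}\label{eq-lip}
\|k^\nu\|_*\le C,\quad\sup_{x\in B}\int b(x-z)^2|\nu|(dz)\le C
\quad\Longrightarrow\quad|\nabla k^\nu|\le C/K.
\end{equation}
We will also use the elementary bounds
\begin{equation}\label{eq-int}
\int_{|x|\le2\ell}b^2\le C\ell,\quad\int_{|x|\le2\ell}b^3\le C\lambda,\quad
\int b^4\le\frac CK,\quad b^2*b^2\le Cb,\quad b^2*b^4\le\frac CKb^2.
\end{equation}
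Unless stated otherwise, space integrals are from now on taken over $B$.

\subsection{Replacing the effective medium by the scatterers}

\begin{prop}\label{prop-flow}
With probability $1-o(1)$ the measure $\nu:=\gamma\sum_{y\in X}\delta_y-v\,dx$ on
$B$ is admissible, $\|k^\nu-k_0\|_*\le1$, and
\begin{equation}\label{eq-b2}
\sup_{x\in B}\sum_{y\in X}b(x-y)^2\le1.
\end{equation}
\end{prop}

\begin{proof}
Give the points of $X$ independent arrival times, uniform in $[0,1]$. Let $N_t$ be
the counting measure of the points which have arrived by time $t$, and let
$\tilde N_t:=N_t-\rho t\,dz$.

We use Freedman's inequality~\cite{Fr,DZ} in the following form. Let $\cM_t$ be
the stochastic integral of a predictable function $h_t(z)$ against $\tilde N$,
with $|h|\le\beta$ and $\rho\int_0^1\!\int|h|^2dz\,dt\le\sigma^2$. Then, for
$s\ge2\max(\beta,\sigma)$,
\begin{equation}\label{eq-fr}
\PP\big(\sup_t|\cM_t|\ge s\big)\le2\exp\big(-c\min(s^2/\sigma^2,s/\beta)\big).
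\end{equation}
This also holds for $h$ with values in a real Hilbert space. Indeed, until
$|\cM|$ reaches $s$, the process $|\cM|^2$ is the sum of a compensator bounded by
$\sigma^2$ and a real martingale whose integrand is bounded by $3s|h|$.

\emph{Step 1: the interpolation.} Define
\[
r_t(x):=-\tau_0\int k_0(x-z)^2\tilde N_t(dz),\qquad
\nu_t:=\gamma N_t-\big(vt+\rho(1-t)\tau_0^2r_t(x)\big)dx.
\]
Then $\nu_0=0$ and $\nu_1=\nu$. The term containing $r_t$ vanishes at both ends;
its role is to cancel the leading part of the drift below. When a point arrives at
$z$, the measure $\nu_t$ jumps by $\gamma\delta_z+\pi_z$, where
\[
\pi_z:=\rho(1-t)\tau_0^3k_0(x-z)^2dx,\qquad
\|\pi_z\|_\sharp\le C\rho\lambda,\qquad\|\gamma\delta_z\|_\sharp\le C/K.
\]
Between the arrivals,
$\dot\nu_t=(-v+\rho\tau_0^2r_t)\,dx-\rho\int\pi_z\,dz$.

Write $k_t:=k^{\nu_t}$, $R_t(x):=k_t(x,x)-k_0(0)$ and $S_t:=R_t-r_t$. Let
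$\theta\le1$ be the first time at which one of the inequalities
\begin{equation}\label{eq-stop}
\|k_t-k_0\|_*<1,\qquad\|S_t\|_{L^2(B)}<\rho^{-1/2},\qquad
\sup_{x\in B}\int b(x-z)^2r_t(z)^2dz<1
\end{equation}
fails, with $\theta=1$ if there is none. By \eqref{eq-pert}, $k_t$ exists and is
right continuous on $[0,\theta]$ and slightly beyond, with $\|k_t\|_*\le C$. It
therefore suffices to show that, with probability $1-o(1)$, \eqref{eq-b2} holds
and \eqref{eq-stop} still holds at $t=\theta$.

For fixed $x$, the $L^2(B)$-valued martingale $b(x-\cdot)r_t$ has
$\beta\le CK^{-3/2}$ and $\sigma^2\le C\rho\ell/K$, by \eqref{eq-int}. The sum in
\eqref{eq-b2} has mean at most $C\rho\ell$, and for it $\beta\le K^{-2}$ and
$\sigma^2\le C\rho$. Apply \eqref{eq-fr} with a small constant $s$ at the points
$x$ of a unit grid, and note that $b$ changes by a bounded factor over unit
distances. This shows that, with probability $1-o(1)$, \eqref{eq-b2} holds and the
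third inequality in \eqref{eq-stop} holds for all $t$. On this event
$|r_t|\le C$, so \eqref{eq-lip} applies to $\nu_t$ for $t\le\theta$.

\emph{Step 2: jumps and drift.} Let $t\le\theta$, and abbreviate $k:=k_{t-}$, and
likewise $R,r,S$. Adding the atom $\gamma\delta_z$ changes $k$ into
\[
k'=k-\tau(z)k(\cdot,z)k(z,\cdot),\qquad
\tau(z):=\big(\tau_0^{-1}+R(z)\big)^{-1},
\]
where $|R|\le1/K$. Adding then $\pi_z$ gives $k''=k'-k'\pi_zk''$. The total jump is
\[
J_z:=k''-k=-\tau(z)k(\cdot,z)k(z,\cdot)-k\pi_zk+\mathcal E_z,
\]
with $\mathcal E_z=(k-k')\pi_zk+k'\pi_z(k-k')+k'\pi_z(k'\pi_zk'')$. For given
$x,y$, put $\Phi(z):=b(x-z)b(z-y)\mathbf 1_B(z)$ and $j:=\Phi+\rho\,b^2*\Phi$. By
\eqref{eq-3g},
\begin{equation}\label{eq-J}
|J_z(x,y)|\le Ce(x,y)j(z),\qquad
|\mathcal E_z(x,y)|\le C\rho\lambda\,e(x,y)j(z).
\end{equation}
Young's inequality, \eqref{eq-small} and \eqref{eq-int} give, on $B$,
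\begin{equation}\label{eq-j}
\|j\|_1\le C\ell,\qquad\|j\|_2^2\le Cb(x-y),\qquad
\|j\|_\infty\le Cb(x-y)/K.
\end{equation}

Between the arrivals $\dot k=-k\dot\nu k$. Hence
\[
k_t-k_0=\cM_t+\int_0^tD_s\,ds,\qquad t\le\theta,
\]
where $\cM$ is the stochastic integral of $J_z$ against $\tilde N$, and
$D=-k\dot\nu k+\rho\int J_z\,dz$. The terms $k\pi_zk$ cancel in $D$, so
\[
D=\int k(\cdot,z)\big(v-\rho\tau_0^2r(z)-\rho\tau(z)\big)k(z,\cdot)\,dz
+\rho\int\mathcal E_z\,dz.
\]
We have $\tau=\tau_0-\tau_0^2R+O(R^2)$ and $R^2\le r^2+2|RS|$, while
$|v-\rho\tau_0|\le C\rho m$ by \eqref{eq-tau}. So the middle factor is at most
$C\rho(m+|S|+r^2)$ in absolute value. Using $m\ell\le2\lambda^2$ and the third
inequality in \eqref{eq-stop}, we obtain
\begin{equation}\label{eq-D}
|D(x,y)|\le C\rho\,e(x,y)\Big(\lambda^2+\int b(x-z)|S(z)|b(z-y)\,dz\Big).
\end{equation}
Now use the Cauchy--Schwarz inequality, the bound on $\|S\|_{L^2(B)}$ and
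$b(x-y)\ge c/\ell$. This yields
\begin{equation}\label{eq-D2}
|D(x,y)|\le Ce(x,y)\big(\rho\,b(x-y)\big)^{1/2}
\le C(\rho\ell)^{1/2}e(x,y)b(x-y).
\end{equation}

\emph{Step 3: the first inequality in \eqref{eq-stop}.} By \eqref{eq-J},
\eqref{eq-j} and \eqref{eq-fr}, for fixed $x,y$,
\[
\PP\Big(\sup_{t\le\theta}|\cM_t(x,y)|\ge\tfrac14e(x,y)b(x-y)\Big)
\le2e^{-c\min(K,1/(\rho\ell))}=2e^{-c\lambda^4}.
\]
Take a net in $B\times B$ of mesh $e^{-\lambda^3}$, with at most $e^{C\lambda^3}$
points. In view of \eqref{eq-D2}, with probability $1-o(1)$ one has
$|k_\theta-k_0|\le eb/2$ at all of them. Since $eb\ge e^{-C\lambda^2}$ on
$B\times B$, \eqref{eq-lip} then gives $\|k_\theta-k_0\|_*\le3/4$.

\emph{Step 4: the second inequality in \eqref{eq-stop}.} The It\^o isometry,
\eqref{eq-j} and \eqref{eq-D2} show that
\begin{equation}\label{eq-var}
\EE|k_{t\wedge\theta}(x,y)-k_0(x-y)|^2\le C\rho\,b(x-y),\qquad
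\text{in particular}\quad\EE R_{t\wedge\theta}(x)^2\le C\rho.
\end{equation}
Write $S_t(x)=\mathcal N_t(x)+\int_0^tD_s(x,x)\,ds$, where
$\mathcal N_t(x):=\cM_t(x,x)-r_t(x)$. The integrand of this martingale is
$J_z(x,x)+\tau_0k_0(x-z)^2$. With $b=b(x-z)$, its absolute value is at most
\[
C\big(|R(z)|\,b^2+|k(x,z)-k_0(x-z)|\,b+\rho\lambda\,b\big).
\]
By \eqref{eq-var} and \eqref{eq-int},
\[
\EE\,\mathcal N_\theta(x)^2\le
C\rho\int\big(\rho b^4+\rho b^3+\rho^2\lambda^2b^2\big)dz\le C\rho^2\lambda.
\]
Hence
$\PP\big(\|\mathcal N_\theta\|_{L^2(B)}\ge\frac12\rho^{-1/2}\big)
\le C\lambda(\rho\ell)^3=o(1)$. Finally, by \eqref{eq-D} and Young's inequality,
the $L^2(B)$ norm of $x\mapsto D(x,x)$ is at most
\[
C\rho\lambda^2\ell^{3/2}+C\rho\ell\,\|S\|_{L^2(B)}=o(\rho^{-1/2}).
\]
Thus $\|S_\theta\|_{L^2(B)}<\rho^{-1/2}$ with probability $1-o(1)$.
\end{proof}

\subsection{The Weyl matrix of the close pairs}

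Let $K':=\lambda^7$. Denote by $X_2$ the set of points of $X$ which have another
point of $X$ within the distance $K'$, and put $X_1:=X\setminus X_2$. A
\emph{pair} is a two-point set $P\subset X$ of diameter at most $K'$ whose distance
to $X\setminus P$ exceeds $K'$. Put
\[
\nu^1:=\gamma\sum_{y\in X_1}\delta_y-v\,dx,\qquad k^1:=k^{\nu^1}.
\]
For $P=\{z,z'\}$ define
\[
A_P:=\begin{pmatrix}
\gamma^{-1}+k^1(z,z)&G_M(z-z')+k^1(z,z')\\
G_M(z-z')+k^1(z,z')&\gamma^{-1}+k^1(z',z')
\end{pmatrix},\qquad\beta_P:=\|A_P^{-1}\|,
\]
and let $b(P,P'):=(\dist(P,P')+K)^{-1}$.

\begin{prop}\label{prop-pair}
With probability $1-o(1)$ the following statements hold.
\begin{itemize}
\item[(a)] $\#X\le\ell^4$, the points of $X$ are at mutual distances at least
$\rho$, and $X_2$ is a union of pairs.
\item[(b)] $\nu^1$ is admissible, $\|k^1-k_0\|_*\le2$, and \eqref{eq-b2} holds with
$X_1$ in place of $X$.
\item[(c)] $\beta_P\le\rho^{-2}$ for all pairs, and
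$\sum_{P\ne P'}\beta_P\beta_{P'}b(P,P')^2\le\lambda^{-1}$.
\end{itemize}
\end{prop}

\begin{proof}
The expected number of points is $\rho\ell^3$. That of couples closer than $\rho$
is at most $C\rho^5\ell^3$, and that of triples of diameter at most $2K'$ is at most
$C(\rho\ell)^3K'^6$. By \eqref{eq-small}, (a) follows.

The probability that $n$ pairs meet a given ball of radius $s$ is at most
$(C\rho^2s^3K'^3)^n/n!$. So, with probability $1-o(1)$, every ball centered in $B$
with radius $s=2^iK\le4\ell$ meets at most $C(\lambda^2+\rho^2s^3K'^3)$ pairs; it
suffices to check this for centers on a unit grid. Summing over $i$, we get
\[
\Big\|\sum_{y\in X_2}\delta_y\Big\|_\sharp
\le C\big(\lambda^2/K+(\rho\ell)^2K'^3\big)=o(1).
\]
Now (b) follows from proposition~\ref{prop-flow} and \eqref{eq-pert}.

Statement (b) is a property of $X_1$ alone. Fix $X_1$ with this property, so that
$|k^1|+|\nabla k^1|\le C/K$ by \eqref{eq-lip}. Fix $z$, and let $z'\in B$ move
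along a ray from $z$, with $d:=|z-z'|$. The eigenvalues of $A_P$ are
\[
\frac1{4\pi a}\pm\frac{e^{-Md}}{4\pi d}+O(1/K).
\]
Thus $\beta_P\le C$ for $d\notin[\frac12,2]$. For $d\in[\frac12,2]$, the formula
for the eigenvalues of a $2\times2$ matrix shows that their derivatives in $d$ are
$\mp(4\pi d^2)^{-1}+O(1/K)$. So both are monotone with speed at least $c$. It
follows that the set of $z'$ with $\beta_P>s$ has volume at most $C/s$ for
$s\ge C$, and that
\[
\int_{|z'-z|\le K'}\min(\beta_P,\rho^{-2})\,dz'\le C(K'^3+\lambda)\le CK'^3.
\]

We now apply the Mecke formula. If the inserted points form pairs of the enlarged
configuration, then the insertion does not change $X_1$, and hence does not change
$k^1$. Therefore, on the event (b), the expected number of pairs with
$\beta_P>\rho^{-2}$ is at most $C\rho^4\ell^3=o(1)$. For distinct pairs
$P\ni z$ and $P'\ni\tilde z$ one has $b(P,P')\le3b(z-\tilde z)$. So, on the same
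event, the sum in (c) with each $\beta$ truncated at $\rho^{-2}$ has expectation at
most
\[
C\rho^4K'^6\iint b(z-\tilde z)^2dz\,d\tilde z
\le C(\rho\ell)^4K'^6\le C\lambda^{-30}.
\]
Markov's inequality gives (c).
\end{proof}

\subsection{Conclusion}

\begin{proof}[\bf Proof of theorem~\ref{th-main}]
We verify \eqref{eq-init} on the event of proposition~\ref{prop-pair}. We write
$\lesssim$ for inequalities which hold up to a factor $\rho^{-C}$.

Let $u$ be a solution in $B$ at an energy $E'$ with $|E'-E|\le e^{-\lambda^3}$,
normalized by $\|u\|_{L^2(B)}=1$. Put $\varphi:=\chi u$, with $\chi$ from
proposition~\ref{prop-cut}, and use the notation of proposition~\ref{prop-red}.
Then $f=f_1+f_2$, where $f_1$ is supported within the distance $1$ of $\partial B$,
$\|f_1\|\lesssim1$ and $\|f_2\|\le e^{-\lambda^3}$. By \eqref{eq-charge} and
\eqref{eq-w}, $\sum|q_y|+\|w\|_\infty\lesssim1$.

Let $\phi(x):=e^{-m\dist(x,Q)}$, and let $|h|_\phi:=\sup\phi|h|$ for a function $h$
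on $B$ or on a subset of $B$. Note that $\phi(x)e(x,z)\le\phi(z)$.

Since $G_M\le e^{-\lambda^3}$ at distances greater than $K'$, equation
\eqref{eq-r1} gives
\begin{equation}\label{eq-q1}
q_x=-\gamma w(x)+\epsilon_x,\qquad|\epsilon_x|\lesssim e^{-\lambda^3},
\qquad x\in X_1.
\end{equation}
Inserting this into \eqref{eq-r2}, we obtain on $B$
\[
(1+k_0\nu^1)w=h+\sum_{y\in X_2}k_0(\cdot-y)q_y,\qquad
h:=g*f+k_0*\Big(vw\mathbf 1_{\RR^3\setminus B}+\sum_{y\in X_1}\epsilon_y\delta_y\Big).
\]
The sources $f_1$ and $w\mathbf 1_{\RR^3\setminus B}$ lie at a distance at least
$L_0-1$ from $Q$, and the other sources are $\lesssim e^{-\lambda^3}$. Hence
$|h|_\phi\lesssim e^{-mL_0}$. By (b),
\begin{equation}\label{eq-w1}
w=h'+\sum_{y\in X_2}k^1(\cdot,y)q_y,\qquad h':=(1-k^1\nu^1)h,\qquad
|h'|_\phi\lesssim e^{-mL_0}.
\end{equation}
Substituting \eqref{eq-w1} into \eqref{eq-r1} at the points of $X_2$ leads to the
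discrete problem
\[
A_Pq_P+\sum_{P'\ne P}k^1_{PP'}q_{P'}=h''_P,\qquad|h''|_\phi\lesssim e^{-mL_0}.
\]
Here $q_P$, $h''_P$ and $k^1_{PP'}$ are the restrictions to $P$ and to
$P\times P'$.

As $mK'\le1$, the weight $\phi$ varies by a bounded factor on each pair. Let
$\phi_P$ be its maximum on $P$, and put $\zeta_P:=\phi_P\beta_P^{-1/2}|q_P|$. Then
\[
\zeta_P\le\beta_P^{1/2}\phi_P|h''_P|
+C\sum_{P'\ne P}\beta_P^{1/2}b(P,P')\beta_{P'}^{1/2}\zeta_{P'}.
\]
By (c), the matrix on the right has Hilbert--Schmidt norm at most
$C\lambda^{-1/2}\le1/2$. Together with $\beta_P\le\rho^{-2}$ this gives
$|q|_\phi\lesssim e^{-mL_0}$ on $X_2$. By \eqref{eq-w1} the same bound holds for
$w$, and by \eqref{eq-q1} it holds for $q$ on $X_1$.

On $Q$ one has $u=w+\sum q_yG_M(\cdot-y)$, and $M\ge2m$. Therefore
$\|u\|_{L^2(Q)}\lesssim e^{-mL_0}$. Since $mL_0=\lambda^2(\frac13+o(1))$, for small
$\rho$ we arrive at
\[
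[u]_Q\le e^{-mL_0/2}[u]_{Q^1}.
\]

Let $I$ be the set of those $E'$ with $|E'-E|\le e^{-\lambda^3}$ and $aE'\ge0$.
Condition \eqref{eq-sign} holds on $I$ with $L=L_0$; for $a<0$ this is because
$|E|\ge v-E=\lambda^4/(9L_0^2)$. Moreover $L_0\ge L_*$ and
$mL_0/2\ge300\lambda\ge300\log L_0$ for small $\rho$, and our event has probability
at least $1-p_*$. So theorem~\ref{th-crit} applies to $I$ with $\mu=m/2$, and
$\mu\ge c\sqrt{v-E'}$ on $I$. Finitely many such intervals cover the energies with
$|E|\le\rho^{1/2}$ that we have to consider. The remaining energies, for $a<0$,
are covered by theorem~\ref{th-neg}.
\end{proof}

\appendix

\section{Proofs of propositions~\ref{prop-cut} and~\ref{prop-gen}}

\begin{proof}[\bf Proof of proposition~\ref{prop-cut}]
By the pigeonhole principle, $\Lambda'$ contains a cubic shell of thickness
$\delta\ge cL^{-4}$ which is free of points of $Y$. Let $\chi$ pass from $1$ to $0$
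in the middle third of this shell, with $|\nabla\chi|\le C\delta^{-1}$ and
$|\Delta\chi|\le C\delta^{-2}$. Then $\chi u$ satisfies \eqref{eq-bc}, and
$(H-E)\chi u=-2\nabla\chi\cdot\nabla u-u\Delta\chi$. In the shell $-\Delta u=Eu$.
So Caccioppoli's inequality bounds the $L^2$ norm of $\nabla u$ on the middle third
by $C\delta^{-1}\|u\|_{L^2(\Lambda')}$.
\end{proof}

\begin{proof}[\bf Proof of proposition~\ref{prop-gen}]
The argument is a version of the standard eigenfunction expansion,
cf.~\cite[section~C.5]{Si}. Let $T$ be the multiplication by
$\langle x\rangle^{-6}$. By \eqref{eq-w},
\[
Tu=TG_1*(H+1)u+\sum_yq_y\,TG_1(\cdot-y),\qquad u\in\cD(\RR^3).
\]
Consider both terms as operators on $\cD(\RR^3)$ with the graph norm. The first one
is Hilbert--Schmidt. By \eqref{eq-charge} and \eqref{eq-as}, the second one is a sum
of rank one operators with summable norms. Hence
$\sigma(J):=\tr\big(T\mathbf 1_J(H)T\big)$ is a locally finite measure. As $T$ has
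dense range, $\sigma$ has the same null sets as the spectral measure of $H$.

Let $(e_n)$ be an orthonormal basis, and let $J_t:=[E-t,E+t]$. By the
differentiation theorem for measures, for $\sigma$-almost every $E$ one has
$\liminf_{t\to0}\sigma(J_t)/t>0$, and there is $n$ with
\[
\lim_{t\to0}\langle Te_n,\mathbf 1_{J_t}(H)Te_n\rangle/\sigma(J_t)>0.
\]
The functions $u_t:=\mathbf 1_{J_t}(H)Te_n/\sigma(J_t)$ satisfy $\|Tu_t\|\le1$ and
$\|(H-E)u_t\|\le t\,\sigma(J_t)^{-1/2}\to0$. Let $Tu$ be a weak limit point of
$Tu_t$. Then $\langle e_n,Tu\rangle>0$, and $u$ is a solution at energy $E$ in every
ball. So $u$ is a generalized eigenfunction.

If $E\in I$, then $u\in L^2(\RR^3)$ by assumption, hence $u\in\cD(\RR^3)$ and $E$ is
an eigenvalue. Thus the restriction of $\sigma$ to $I$ is carried by the countable
set of eigenvalues.
\end{proof}

\end{document}
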